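\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{set}[thm]{Setting}
\numberwithin{equation}{section}

\begin{document}

\title[Incomplete flat holomorphic Riemannian metrics]{An incomplete integral affine manifold and its applications to flat holomorphic Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
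We construct a closed three-manifold with an incomplete affine structure whose linear holonomy is an abelian subgroup of $\mathrm{SL}(3,\Z)$. From it we obtain, in every complex dimension $n\ge 6$, a compact complex manifold that admits holomorphic Riemannian metrics, all of which are flat and geodesically incomplete. This manifold satisfies the Bochner principle, but its universal cover is not Stein and its fundamental group is not virtually solvable. We also obtain incomplete closed flat pseudo-Riemannian manifolds of every signature $(p,q)$ with $p,q\ge 3$, and incomplete compact complex affine manifolds with a parallel holomorphic volume form in every dimension $n\ge 3$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A compact K\"ahler manifold with a holomorphic Riemannian metric is finitely covered by a complex torus \cite{IKO}. Biswas, Dumitrescu and Guenancia extended this to manifolds in Fujiki class $\mathcal C$ carrying a nef and big class \cite[Theorem C]{BDG}; see \cite{BCDG} for later developments. Their argument has two steps. A Bochner principle first shows that the holomorphic metric is flat. A parallel K\"ahler form then shows that this flat structure is complete, so that Bieberbach's theorem applies.

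Without a K\"ahler type hypothesis there are further examples, such as the threefolds of Ghys \cite{Gh}. Dumitrescu and Zeghib proved that every compact complex threefold with a holomorphic Riemannian metric has a finite cover carrying one of constant curvature \cite{DZ}. As they explain in \cite[\S 1.1]{DZ}, what then stands in the way of uniformization is the second step above: \emph{is a flat holomorphic Riemannian metric on a compact complex manifold complete?}

A positive answer, in every dimension, is predicted by the conjecture of Markus \cite{Ma} that a closed affine manifold with parallel volume is complete. The conjecture holds when the holonomy is nilpotent \cite{FGH} or the linear holonomy is distal \cite{Fr}. Carri\`ere proved it for flat Lorentzian manifolds \cite{Ca}, and Klingler extended his theorem to Lorentzian manifolds of constant curvature \cite{Kl}. Completeness has been expected for closed flat pseudo-Riemannian manifolds of every signature \cite[\S 1.3]{Ba}. Under the extra assumption that the manifold is a quotient of an open subset of the model, it was proved by Tholozan for Hermite--Lorentz metrics \cite{Tho}, and by Diaf, Galiay and Hanounah in signature $(2,2)$ \cite{DGH1}; see also \cite{DGH2}.

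Our purpose is to show that completeness fails in both the holomorphic and the pseudo-Riemannian setting. All the examples are torus bundles over the following manifold (see Theorem~\ref{main}).

\begin{bigthm}\label{thmA}
There is a closed connected three-manifold $B$ with an affine structure such that:
\begin{enumerate}
\item the linear holonomy group is abelian and conjugate to a subgroup of $\mathrm{SL}(3,\Z)$;
\item the affine structure is incomplete;
\item $\pi_1(B)$ surjects onto the fundamental group of a closed hyperbolic three-manifold.
\end{enumerate}
\end{bigthm}

Parallel volume alone would not give the applications below. They rest on the integrality in (1), which makes it possible to compactify the fibers of $TB$ and $T^*B$. The first application is the following (see Theorem~\ref{real}).

\begin{bigthm}\label{thmB}
\leavevmode
\begin{enumerate}
\item For all $p,q\ge 3$, there is a closed flat pseudo-Riemannian manifold of signature $(p,q)$ which is geodesically incomplete.
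\item For every $n\ge 3$, there is a compact complex $n$-fold with an incomplete complex affine structure admitting a parallel holomorphic volume form.
\end{enumerate}
The fundamental groups of these manifolds are not virtually solvable.
\end{bigthm}

For holomorphic Riemannian metrics, the defect cannot be repaired by changing the metric (see Theorem~\ref{holo}).

\begin{bigthm}\label{thmC}
For every $n\ge 6$, there is a compact connected complex $n$-fold $Y$ with a flat holomorphic Riemannian metric $g$ such that:
\begin{enumerate}
\item every holomorphic tensor on $Y$ is parallel for the Levi-Civita connection of $g$;
\item every holomorphic Riemannian metric on $Y$ is flat and geodesically incomplete;
\item the universal cover of $Y$ is not Stein, and $\pi_1(Y)$ is not virtually solvable.
\end{enumerate}
\end{bigthm}

Thus the Bochner principle and flatness, even taken together, do not imply uniformization outside the K\"ahler world.

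To construct $B$, we start from a cover of the flat three-torus branched along three disjoint coordinate circles. We deform its branched affine structure so that the holonomy of each branch curve expands along the curve and contracts in both normal directions. The complement of the branch curves is then the interior of a compact affine manifold with totally geodesic boundary, and we double it. The deformation has diagonal linear holonomy, which we choose to consist of roots of units in a cubic field; it becomes integral on a finite cover. The main point is that this deformation is unobstructed. We prove it by writing each coordinate form, up to an exact form, in terms of surfaces on which the linear holonomy is trivial.

Several ingredients are borrowed. The hyperbolic structure on the branched cover is the dodecahedral one in Thurston's description of the Borromean rings \cite[Chapter 13]{Th}. The auxiliary surface $S$ is the quaternion origami of \cite{HS}. The finite covers come from the separability theorems of \cite{Sc,ALR,Mi}, used in the spirit of Wise's special quotients \cite{Wi}. Doubling along totally geodesic tori is familiar in projective geometry \cite{BDL}, and the torus bundles over an integral affine manifold are classical \cite{Du}.

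Our method says nothing about holomorphic Riemannian metrics in dimension at most five, or about signature $(2,q)$. Nor does it settle the completeness conjecture of \cite{DZ} for non-zero constant curvature.

\section{Branched covers of the torus and affine structures}

\subsection{Affine structures with diagonal holonomy}

An affine structure on a connected $k$-manifold $E$ is given by a local diffeomorphism $D:\widetilde E\longrightarrow\R^k$, the developing map, equivariant under a holonomy representation $\pi_1(E)\longrightarrow \mathrm{GL}(k,\R)\ltimes\R^k$. It is \emph{complete} if $D$ is a diffeomorphism, or equivalently if all geodesics are defined for all time. We will produce affine structures as follows.

\begin{lemm}\label{coframe}
Let $u_1,u_2,u_3$ be closed $1$-forms on a connected three-manifold $E$, and let $(\theta_1,\theta_2,\theta_3)$ be a coframe with $d\theta_j=u_j\wedge\theta_j$. Write $u_j=dU_j$ on $\widetilde E$. Then $e^{-U_j}\theta_j=dD_j$ for some functions $D_j$, and $(D_1,D_2,D_3)$ is the developing map of an affine structure whose linear holonomy along a loop $\gamma$ is $\diag\big(\exp(-\int_\gamma u_j)\big)$.
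\end{lemm}

\begin{proof}
The form $e^{-U_j}\theta_j$ is closed, and $\gamma$ multiplies it by $\exp(-\int_\gamma u_j)$.
\end{proof}

\subsection{A hyperbolic branched cover}

Let $T=\R^3/\Z^3$, with coordinates $x_i$ indexed by $i\in\Z/3\Z$. Consider the three disjoint circles
$$L_i=\{x_{i+1}=\tfrac12,\ x_{i+2}=0\},\qquad L=L_1\cup L_2\cup L_3 .$$

In $\R^2/\Z^2$, with coordinates $(a,b)$, let $c_1=\{b=\frac12\}$ and $c_2=\{a=0\}$. These loops freely generate the fundamental group of the complement of the point $(\frac12,0)$. Send them to the generators $\mathbf i,\mathbf j$ of the quaternion group $Q$ of order eight. Their commutator goes to $-1$, so we get a Galois branched cover
$$q:S\longrightarrow \R^2/\Z^2$$
whose ramification points all have index two. The pulled back flat metric on $S$ has cone angle $4\pi$ at these points. They are fixed by the deck transformation $\iota$ corresponding to $-1$.

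Let $M_0$ be a connected component of
$$\{(x,y_1,y_2,y_3)\in T\times S^3\ \mid\ q(y_i)=(x_{i+1},x_{i+2})\ \text{ for all } i\},$$
and let $p_i:M_0\longrightarrow S$ be given by $y_i$. As the $L_i$ are disjoint, $M_0$ is a smooth closed three-manifold, and $M_0\longrightarrow T$ is a finite cover branched with index two everywhere over $L$.

On any cover of $M_0$ we keep the notation $x_i$, $p_i$. A component of the preimage of $L_i$ is called an \emph{$i$-line}, and a \emph{line} is an $i$-line for some $i$. The map $(p_i,x_i):M_0\longrightarrow S\times\R/\Z$ is a finite branched cover, ramified only along the $j$-lines with $j\neq i$.

Let $X$ be the universal cover of $M_0$. It is also the universal cover of the orbifold $T$ with cone order two along $L$. Denote by $\Gamma$ the deck group of $X\longrightarrow T$, and by $\Gamma_0=\pi_1(M_0)$ its finite index subgroup.

\begin{lemm}\label{hyp}
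One can identify $X$ with $\HH^3$ so that the lines are geodesics and $\Gamma$ is a cocompact discrete group of isometries, commensurable with the reflection group of the regular right-angled dodecahedron.
\end{lemm}

\begin{proof}
The preimage of $L$ in $\R^3$ meets the cube $[0,1]^3$ in six segments, one bisecting each face. They subdivide its boundary into the twelve pentagons of a dodecahedron. Identify the cube with the regular right-angled hyperbolic dodecahedron, equivariantly for the three reflections $x_i\mapsto 1-x_i$. Extend the metric to $\R^3$ by reflecting in the faces of the cube. This gives a hyperbolic cone metric, invariant under $\Z^3$, with cone angle $\pi$ along the preimage of $L$ and no other singularity. The orbifold $\R^3/(2\Z)^3$ finitely covers both $T$ and the reflection orbifold of the dodecahedron.
\end{proof}

Quasiconvex subgroups of the dodecahedral reflection group, and hence of $\Gamma$, are closed in the profinite topology (\cite{Sc}, \cite[Theorem 3.1]{ALR}). Minasyan proved that in any word hyperbolic group with this property, products of finitely many quasiconvex subgroups are closed as well \cite[Theorem 1.1]{Mi}. So we have:

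\begin{thm}\label{sep}
If $H_1,H_2,H_3$ are quasiconvex subgroups of $\Gamma$, then $H_1H_2H_3$ is closed in the profinite topology of $\Gamma$.
\end{thm}

\subsection{Surfaces which weave between the lines}

The graph $q^{-1}(c_1\cup c_2)$ has vertex set $Q$. Its edges over $c_1$ join $g$ to $g\mathbf i$, and those over $c_2$ join $g$ to $g\mathbf j$.

\begin{lemm}\label{f}
There is a smooth map $f:S\longrightarrow\R/\Z$, constant near each ramification point, such that:
\begin{enumerate}
\item $f\neq 0$ on $q^{-1}(c_1)$, and $f\neq\frac12$ on $q^{-1}(c_2)$;
\item each component of $q^{-1}(c_1)$ or of $q^{-1}(c_2)$ contains a vertex where $f\in(0,\frac12)$ and a vertex where $f\in(\frac12,1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $f:Q\longrightarrow\{\pm\frac14\}$ with $f(-g)=-f(g)$. Extend it affinely to the edges, with values in $[\frac14,\frac34]$ over $c_1$ and in $[-\frac14,\frac14]$ over $c_2$. Then (1) holds. So does (2), because $\mathbf i^2=\mathbf j^2=-1$ shows that each component contains a pair of vertices $\pm g$.

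Each face of the graph is a disc around a ramification point, and $\iota$ acts on its boundary as a half-turn. Since $f\circ\iota=-f$, the degree of $f$ on this boundary is zero. Hence $f$ extends to $S$, and we can take it constant near the ramification points. Conditions (1) and (2) are open, so we can make $f$ smooth.
\end{proof}

The map $-f$ has the same properties. Define closed surfaces in $M_0$ by
$$\Sigma_i^{\pm}=\{x_i=\pm f\circ p_i\}.$$
The $(i+1)$-lines have $x_i=0$ and are sent by $p_i$ into $q^{-1}(c_1)$. The $(i+2)$-lines have $x_i=\frac12$ and are sent into $q^{-1}(c_2)$. By Lemma~\ref{f}\,(1), $\Sigma_i^\pm$ is disjoint from all these lines. Therefore $p_i:\Sigma_i^\pm\longrightarrow S$ is a finite \emph{unramified} cover.

The same is true of the level surface $\{x_i=\frac14\}$. If $\Sigma$ is a component of any of these surfaces, then $\pi_1(\Sigma)\to\Gamma_0\to\pi_1(S)$ is injective with image of finite index. So $\pi_1(\Sigma)$ is undistorted in $\Gamma_0$, hence quasiconvex \cite[III.$\Gamma$.3.6]{BH}.

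\begin{lemm}\label{noline}
No non-zero multiple of a line of $M_0$ is freely homotopic to a loop in $\Sigma_i^\pm$.
\end{lemm}

\begin{proof}
Suppose that a loop $\gamma\subset\Sigma_i^\pm$ is freely homotopic to $\ell^k$, with $\ell$ a line and $k\ne0$.

If $\ell$ is an $i$-line, then $p_i(\ell)$ is a point, so $\gamma$ is null-homotopic. This is absurd, since $x_i$ has non-zero degree on $\ell$.

Let $\ell$ be an $(i+1)$-line. Then $p_i(\ell^k)$ runs monotonically around a component of $q^{-1}(c_1)$. By lifting a homotopy to $\Sigma_i^\pm$, we may assume that $p_i(\gamma)$ does the same. Now apply $p_{i+2}$. The coordinates on its target $S$ are $(x_i,x_{i+1})$, with cone points over $(\frac12,0)$. The curve $p_{i+2}(\ell^k)$ is a closed geodesic in $\{x_i=0\}$, and it meets no cone point.

Along $p_{i+2}(\gamma)$, the coordinate $x_{i+1}$ is monotone and $x_i$ stays in $(0,1)$. Each time $x_{i+1}=0$, the curve passes on one side of a cone point, and both sides occur by Lemma~\ref{f}\,(2). Push the curve linearly onto $\{x_i=\frac12\}$. We get a closed curve made of saddle connections which, at each cone point, makes the angle $\pi$ on the side it came from and $3\pi$ on the other. It is thus a closed geodesic of the non-positively curved surface $S$, and it is freely homotopic to $p_{i+2}(\ell^k)$. By the flat strip theorem \cite[II.2.13]{BH}, suitable lifts of the two geodesics bound a flat strip. So all the angles on one side are equal to $\pi$, which is a contradiction.

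If $\ell$ is an $(i+2)$-line, we argue in the same way with $c_2$ and $p_{i+1}$. The coordinates on the target are now $(x_{i+2},x_i)$, the line has $x_i=\frac12$, and along $\gamma$ we have $x_i\in(-\frac12,\frac12)$. We push $p_{i+1}(\gamma)$ onto $\{x_i=0\}$.
\end{proof}

\subsection{Cohomology classes on a finite cover}

\begin{prop}\label{classes}
There are a finite connected cover $M\longrightarrow M_0$ and classes $v_1,v_2,v_3\in H^1(M,\Z)$ such that:
\begin{enumerate}
\item each $v_i$ restricts to zero on the preimage of each $\Sigma_j^\pm$;
\item for every $j$-line $\ell\subset M$, we have $v_i(\ell)\neq0$ if and only if $i=j$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a \emph{sheet} any $\Gamma$-translate of a component of the preimage in $X$ of some $\Sigma_j^\pm$. The sheets form a locally finite family of uniformly quasiconvex subsets, and their stabilizers are quasiconvex.

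Fix $i$ and an $i$-line $\lambda\subset X$. Lift $x_i$ to a function $X\longrightarrow\R$. Each element of $\Gamma$ changes it by a constant, so it is coarsely Lipschitz. Choose $g\in\Gamma$ preserving $\lambda$ with $x_i\circ g=x_i+1$. The points of $\lambda$ where $x_i\in\frac14+\Z$ form one orbit $\{g^ko\}_{k\in\Z}$. Let $A$ be the component of $\{x_i\in\frac14+\Z\}$ containing $o$, and $K\subset\Gamma$ its stabilizer, which is quasiconvex.

\smallskip\noindent
\emph{Step 1. For $n$ large, no sheet meets both $A$ and $g^nA$.}
The function $x_i$ is constant on $A$ and unbounded on each ray of $\lambda$. So the limit set of the quasiconvex set $A$ contains no endpoint of $\lambda$, and the orthogonal projection of $A$ to $\lambda$ is bounded. Hence there are constants $C,R$, independent of $n$, such that a sheet $\Sigma$ meeting $A$ and $g^nA$ passes within distance $R$ of $g^ko$ whenever $C\le k\le n-C$.

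The sheets $g^{-k}\Sigma$ then all meet the closed ball of radius $R$ about $o$. For $n$ large two of them coincide, by local finiteness. So a non-zero power of $g$, which we may take in $\Gamma_0$, preserves $\Sigma$. After conjugation in $\Gamma$, this contradicts Lemma~\ref{noline}. We fix such an $n>0$.

\smallskip\noindent
\emph{Step 2. Passing to a finite cover.}
Let $\mathcal B$ be the set of $\gamma\in\Gamma$ such that either $\gamma A=A$, or some sheet meets both $A$ and $\gamma A$. As $K$ acts cocompactly on $A$, the sheets meeting $A$ fall into finitely many $K$-orbits. It follows that $\mathcal B$ is the union of $K$ and of finitely many sets $KHcK=KH(cKc^{-1})c$, with $H$ the stabilizer of a sheet and $c\in\Gamma$. By Theorem~\ref{sep}, $\mathcal B$ is closed.

Since $g^n\notin\mathcal B$, there is a finite index normal subgroup $N\lhd\Gamma$, contained in $\Gamma_0$, with $Ng^n\cap\mathcal B=\emptyset$. The images $A_0$ and $A_1$ of $A$ and $g^nA$ in $X/N$ are then disjoint, closed, two-sided surfaces, and the image of a sheet never meets both.

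\smallskip\noindent
\emph{Step 3. A dihedral quotient.}
Recording the successive crossings of a loop with $A_0$ and $A_1$ defines a homomorphism
$$N\longrightarrow \langle s_0,s_1\mid s_0^2=s_1^2=1\rangle .$$
The stabilizer in $N$ of a sheet has finite image, because the corresponding loops miss $A_0$ or $A_1$. A $j$-line with $j\ne i$ has $x_i\in\frac12\Z$, so it misses both surfaces and has trivial image.

Write $\{k\mid g^k\in NK\}=d\Z$. The image of $\lambda$ crosses $A_0$ at the points $g^ko$ with $k\in d\Z$, and $A_1$ at those with $k\in n+d\Z$. As $n\notin d\Z$, these crossings alternate. So this closed curve is sent to a non-trivial power of $s_0s_1$.

Replace $N$ by a finite index normal subgroup of $\Gamma$ which is mapped into $\langle s_0s_1\rangle\cong\Z$. We can take the same subgroup $N$ for the three values of $i$, and we set $M=X/N$. Let $\mathcal V_i\subset H^1(M,\Z)$ be the group of classes vanishing on the images of all sheets and of all $j$-lines with $j\neq i$. We have found an element of $\mathcal V_i$ which is non-zero on one $i$-line. Now $\Gamma$ preserves $\mathcal V_i$ and permutes the $i$-lines transitively. So a general element $v_i$ of $\mathcal V_i$ is non-zero on each of the finitely many $i$-lines of $M$.
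\end{proof}

\subsection{Deformation of the branched structure}

The polynomial $t^3-6t^2+5t-1$ is irreducible with discriminant $49$. Its roots $\eta_1,\eta_2,\eta_3$ are therefore units of norm one in a cyclic cubic field $F$. One of them is larger than $1$, and the other two lie in $(0,1)$. We can thus number the real embeddings $\sigma_j$ of $F$ so that
\begin{equation}\label{units}
\sigma_i(\eta_i)>1,\qquad 0<\sigma_j(\eta_i)<1\quad(j\neq i).
\end{equation}
For $\eta$ in the group $\mathcal U$ generated by the $\eta_i$, the matrix $\sigma(\eta)=\diag(\sigma_j(\eta))$ has determinant one and preserves the lattice
$$\Lambda=(\sigma_1,\sigma_2,\sigma_3)(\mathcal O_F)\subset\R^3 .$$

Let $M$ and $v_i$ be as in Proposition~\ref{classes}, and let $M^\circ$ be the complement of the lines in $M$. On $M^\circ$ the forms $dx_j$ are a coframe. We first rewrite them using the surfaces $\Sigma_j^\pm$.

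Define $y_j^\pm=x_j\mp f\circ p_j:M\longrightarrow\R/\Z$. Choose a small $\delta>0$ such that the closed set $N_j^\pm=\{|y_j^\pm|\le\delta\}$ meets no $i$-line with $i\neq j$. Then $(p_j,y^\pm_j):N_j^\pm\longrightarrow S\times[-\delta,\delta]$ is an unramified cover. So $N_j^\pm$ deformation retracts onto the preimage of $\Sigma_j^\pm$, and every $v_i$ restricts to zero on it.

Let $\beta=b(t)\,dt$ be a $1$-form on $\R/\Z$ of integral one, with $b$ smooth, even and supported in $(-\delta,\delta)$. Let $\psi$ be the odd function on $\R/\Z$ with $d\psi=dt-\beta$. Set
$$\beta_j^\pm=(y_j^\pm)^*\beta,\qquad G_j=\tfrac12\big(\psi(y_j^+)+\psi(y_j^-)\big).$$
Since $y_j^++y_j^-=2x_j$, we have
\begin{equation}\label{split}
dx_j=\tfrac12(\beta_j^++\beta_j^-)+dG_j .
\end{equation}
Moreover $G_j=0$ wherever $x_j\in\frac12\Z$, because $\psi$ is odd. In particular $G_j$ vanishes on every $i$-line with $i\ne j$.

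Choose small disjoint closed tubes around the lines. The tube $V_\ell$ around an $i$-line $\ell$ has the form $(\R/P\Z)\times\widehat\Delta$, where the first factor is parametrized by $x_i$. Here $\widehat\Delta$ is the double cover, branched at $0$, of a disc $\{|\xi|\le r\}$ with coordinates $\xi_j=x_j-x_j(\ell)$, $j\neq i$. For $r$ small, the following hold on $V_\ell$:
\begin{itemize}
\item for $j\ne i$ we have $\beta_j^\pm=0$, and hence $G_j=\xi_j$ by \eqref{split};
\item $f\circ p_i$ is constant, so $y_i^\pm$ depends only on $x_i$.
\end{itemize}
By Proposition~\ref{classes}\,(2), we can represent the classes $v_j$ by closed forms such that, on each such tube, $v_i=c_\ell\,dx_i$ for a constant $c_\ell\neq0$, and $v_j=0$ for $j\ne i$.

Put $\nu_j=\sum_i \log\sigma_j(\eta_i)\,v_i$, and choose a primitive $\varphi_j^\pm$ of $\nu_j$ on $N_j^\pm$. For an integer $m\ge1$, define smooth forms on $M$ by
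\begin{equation}\label{theta}
u_j=\frac{\nu_j}{m},\qquad
\theta_j=\tfrac12\big(e^{\varphi_j^+/m}\beta_j^++e^{\varphi_j^-/m}\beta_j^-\big)+dG_j-G_ju_j .
\end{equation}

\begin{prop}\label{deform}
For $m$ large, the forms \eqref{theta} define an affine structure on $M^\circ$ whose linear holonomy takes values in $\{\sigma(\eta)^{1/m}\mid\eta\in\mathcal U\}$.

On the punctured tube around an $i$-line $\ell$, set $t=-\mathrm{sign}(c_\ell)\,x_i$. This structure then has affine coordinates
\begin{equation}\label{coord}
s=s(t),\qquad w_j=e^{a_jt}\xi_j\quad(j\ne i),
\end{equation}
where $a_i>0$, $a_j<0$ for $j\neq i$, and $s:\R\longrightarrow(0,\infty)$ is an increasing diffeomorphism with $s(t+P)=e^{a_iP}s(t)$. In these coordinates $\theta_i$ is a multiple of $ds$ and $\theta_j$ is a multiple of $dw_j$.
\end{prop}

\begin{proof}
Each of the forms $e^{\varphi_j^\pm/m}\beta_j^\pm$ and $dG_j-G_ju_j$ satisfies $d\theta=u_j\wedge\theta$. So $d\theta_j=u_j\wedge\theta_j$. By \eqref{split}, $\theta_j$ converges uniformly to $dx_j$ as $m\to\infty$. For $m$ large, the $\theta_j$ are therefore a coframe on the compact complement of the open tubes.

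On $V_\ell$ we have $u_j=-a_j\,dt$ for all $j$, with $a_j=\frac{|c_\ell|}m\log\sigma_j(\eta_i)$. The signs of the $a_j$ are given by \eqref{units}. The properties of the tube listed above give
$$\theta_i=\pm h(t)\,dt,\qquad \theta_j=d\xi_j+a_j\xi_j\,dt\quad(j\neq i),$$
with $h$ a $P$-periodic function which is positive for $m$ large. Hence the $\theta_j$ are also a coframe on $V_\ell\smallsetminus\ell$, and Lemma~\ref{coframe} applies to $M^\circ$. The linear holonomy along $\gamma$ is $\sigma(\eta)^{1/m}$, where $\eta=\prod_k\eta_k^{-v_k(\gamma)}$.

Finally, $e^{a_jt}\theta_j=dw_j$ for $j\ne i$, and $e^{a_it}\theta_i=\pm ds$ with $s(t)=\int_{-\infty}^te^{a_i\tau}h(\tau)\,d\tau$.
\end{proof}

\subsection{Compactification and doubling}

The three coordinate axes of $\R^3$ are preserved by all the linear holonomies in what follows.

\begin{thm}\label{main}
There is a closed connected affine three-manifold $B$ such that:
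\begin{enumerate}
\item its linear holonomy group is a non-trivial subgroup of $\sigma(\mathcal U)$, so that it is abelian, has determinant one and preserves $\Lambda$;
\item $B$ is incomplete;
\item $\pi_1(B)$ surjects onto a finite index subgroup of $\pi_1(M)$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix an $i$-line $\ell$ and use the coordinates \eqref{coord}. Let $W$ be the connected double cover of $\R^2\smallsetminus\{0\}$. The contracting linear flow $A_t=\diag(e^{a_jt})_{j\ne i}$ lifts to $W$, and $W/\langle A_P\rangle$ is a torus.

For $w\in W$, let $\tau(w)$ be the unique real number with $|A_{-\tau(w)}w|=r$, and put $\rho(w)=s(\tau(w))$. Then
$$\rho(A_Pw)=e^{a_iP}\rho(w),\qquad \rho(w)\to\infty\ \text{ as }\ |w|\to0 .$$
For $w=A_t\xi$, the condition $|\xi|<r$ is equivalent to $t<\tau(w)$. So \eqref{coord} identifies the interior of $V_\ell\smallsetminus\ell$ with the part $\{s>0\}$ of the affine manifold
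\begin{equation}\label{slab}
Z_\ell=\{(s,w)\in\R\times W\ \mid\ |s|<\rho(w)\}\,\big/\,(s,w)\sim(e^{a_iP}s,A_Pw).
\end{equation}
The map $(s,w)\mapsto(s/\rho(w),w)$ is a diffeomorphism from $Z_\ell$ onto the product of $(-1,1)$ with the torus $W/\langle A_P\rangle$. The boundary of $V_\ell$ corresponds to $s/\rho\to1$, and the end of $M^\circ$ at $\ell$ to $s/\rho\to0$.

Adding the torus $T_\ell=\{s=0\}$ for each $\ell$ therefore turns $M^\circ$ into a compact affine manifold $\overline{M^\circ}$ with totally geodesic boundary. Its double $B_0$ is a closed connected affine manifold: the second copy of $M^\circ$ is attached to $Z_\ell$ through the affine involution $s\mapsto-s$.

The linear holonomy of $B_0$ is diagonal. Up to the signs of its entries, it factors through the folding map $B_0\longrightarrow\overline{M^\circ}$. So the linear holonomy group is finitely generated and abelian, and by Proposition~\ref{deform} its $2m$-th powers lie in $\sigma(\mathcal U)$. These powers form a subgroup of finite index. Let $B\longrightarrow B_0$ be the corresponding finite cover. Its linear holonomy is non-trivial, because that of $T_\ell$ is infinite. This proves (1).

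A radial segment $\kappa\mapsto(0,(1-\kappa)w)$, $0\le\kappa<1$, defines a geodesic in the compact torus $T_\ell$. It has no limit as $\kappa\to1$, because its lift to the covering space $W$ has none. This proves (2).

The folding map and the inclusion $M^\circ\subset M$ induce surjections $\pi_1(B_0)\to\pi_1(M^\circ)\to\pi_1(M)$. This proves (3).
\end{proof}

As $M$ is a closed hyperbolic manifold by Lemma~\ref{hyp}, Theorem~\ref{thmA} follows.

\begin{rema}
The developing map of $B$ is not injective, since $W$ is a double cover. The linear holonomy contains elements contracting two independent directions. These are the reasons why the completeness theorems of \cite{Tho,DGH1} and of \cite{Ca}, respectively, have no counterpart for $B$ and the bundles over it.
\end{rema}

\section{Geometric structures on torus bundles}

\subsection{Two torus bundles}

A \emph{holomorphic Riemannian metric} is a holomorphic section of $\mathrm{S}^2T^*_Y$ which is non-degenerate at every point. It has a holomorphic Levi-Civita connection, and it is flat exactly when it has constant coefficients in suitable local coordinates. A holomorphic affine connection is \emph{geodesically complete} if all its geodesics are defined on the whole of $\C$.

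\begin{defi}
Let $E$ be a closed connected affine $k$-manifold whose linear holonomy preserves a lattice $\Lambda_E\subset\R^k$. We set
$$Y(E)=TE/\Lambda_E,\qquad E^\vee=T^*E/\Lambda_E^*,$$
where $\Lambda_E^*$ is the dual lattice. These are torus bundles over $E$.
\end{defi}

Let $x$ be an affine coordinate system on $E$, and let $y$ and $\zeta$ be the induced linear coordinates on the fibers of $TE$ and $T^*E$. The charts $z=x+\sqrt{-1}\,y$ make $Y(E)$ a compact complex affine manifold of dimension $k$, with the same linear holonomy group as $E$. In particular, a parallel tensor on $E$ complexifies to a parallel holomorphic tensor on $Y(E)$.

The charts $(x,\zeta)$ make $E^\vee$ a closed affine manifold. Its linear holonomy preserves the lattice $\Lambda_E\oplus\Lambda_E^*$ and the quadratic form $\sum_j dx_j\,d\zeta_j$ of signature $(k,k)$.

In both bundles the zero section is a closed, totally geodesic copy of $E$. So if $E$ is incomplete, then so are $Y(E)$ and $E^\vee$. Their fundamental groups surject onto $\pi_1(E)$.

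\subsection{Pseudo-Riemannian and complex affine manifolds}

Write $\mathbb T^k=\R^k/\Z^k$, and let $B$ be the manifold of Theorem~\ref{main}.

\begin{thm}\label{real}
For $p,q\ge3$, the closed manifold $B^\vee\times\mathbb T^{p+q-6}$ has an incomplete flat pseudo-Riemannian metric of signature $(p,q)$. For $n\ge3$, the compact complex affine manifold $Y(B\times\mathbb T^{n-3})$ is incomplete and has a parallel holomorphic volume form. None of their fundamental groups is virtually solvable.
\end{thm}

\begin{proof}
For the first assertion, take the product of $\sum dx_j\,d\zeta_j$ with a constant metric of signature $(p-3,q-3)$. For the second, complexify the parallel volume form of $B\times\mathbb T^{n-3}$. Incompleteness follows from Theorem~\ref{main}\,(2). By Theorem~\ref{main}\,(3), the fundamental groups surject onto that of a closed hyperbolic three-manifold, which contains a non-abelian free group.
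\end{proof}

\subsection{A Bochner principle}

\begin{set}\label{setting}
Let $n\ge6$, $E=B^\vee\times\mathbb T^{n-6}$ and $Y=Y(E)$. We denote by $\nabla$ the flat torsion-free holomorphic connection of $Y$, and by $g$ the complexification of a parallel pseudo-Riemannian metric on $E$.
\end{set}

Then $g$ is a flat holomorphic Riemannian metric on $Y$, with Levi-Civita connection $\nabla$.

\begin{prop}\label{bochner}
In Setting~\ref{setting}, every holomorphic tensor on $Y$ is parallel for $\nabla$.
\end{prop}

\begin{proof}
We first show that the translations in the holonomy group of $B$ span $\R^3$. Their span is invariant under the linear holonomy, which contains some $\sigma(\eta)$ with $\eta\neq1$. Such a totally positive unit is irrational, so $\sigma(\eta)$ has three distinct eigenvalues, all different from $1$. The span is therefore a sum of coordinate axes.

Suppose that it misses the $j$-th axis. Commutators in the holonomy group are translations, so this group acts on the $j$-th affine coordinate $x_j$ through an abelian group. The latter contains a non-trivial dilation, hence fixes a point $c$. The vector field $(x_j-c)\,\partial/\partial x_j$ then descends to $B$ and has divergence $1$ for the parallel volume form. This is impossible on a closed manifold.

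It follows that the translations in the holonomy group of $E$ span $\R^n$. Let $D$ be the developing map of $E$. A holomorphic tensor on $Y$ lifts to a holomorphic map $\Phi$ from $\widetilde E\times(\R^n/\Lambda_E)$ to a fixed space of tensors. Expand $\Phi$ in a Fourier series along the second factor. By the Cauchy--Riemann equations and the connectedness of $\widetilde E$,
$$\Phi(e,y)=\sum_{\lambda\in\Lambda_E^*}\Phi_\lambda\exp\big(2\pi\langle\lambda,\,D(e)+\sqrt{-1}\,y\rangle\big)$$
with constant tensors $\Phi_\lambda$. If the translation by $b$ belongs to the holonomy group, then invariance of $\Phi$ gives $\Phi_\lambda\,(e^{2\pi\langle\lambda,b\rangle}-1)=0$. Hence $\Phi_\lambda=0$ for all $\lambda\ne0$.
\end{proof}

\subsection{Holomorphic Riemannian metrics}

The next statement, together with Proposition~\ref{bochner}, gives Theorem~\ref{thmC}.

\begin{thm}\label{holo}
In Setting~\ref{setting}, every holomorphic Riemannian metric on $Y$ is flat and geodesically incomplete. The universal cover of $Y$ is not Stein, and $\pi_1(Y)$ is not virtually solvable.
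\end{thm}

\begin{proof}
By Proposition~\ref{bochner}, any holomorphic Riemannian metric on $Y$ is parallel for $\nabla$. So $\nabla$ is its Levi-Civita connection, and $\nabla$ is flat and incomplete. The group $\pi_1(Y)$ surjects onto $\pi_1(B)$, which is not virtually solvable.

The universal cover $\widetilde Y=\widetilde E\times\R^n$ is a Riemann domain over $\C^n$. Let $d>0$ be its boundary distance, that is, the radius of the largest Euclidean ball about a point on which the developing map has a section through that point. This function does not depend on $y$. If $\widetilde Y$ were Stein, then $-\log d$ would be plurisubharmonic \cite[\S5.4]{Ho}. It would therefore be convex in the affine coordinates of $\widetilde E=\widetilde B\times\R^{n-3}$.

Normalize the developing map so that it is given by $(s,w)$ on a lift of the manifold $Z_\ell$ of \eqref{slab}. Consider a point with $s=0$ and $|w|$ small. Since $\rho\to\infty$ as $|w|\to 0$, the open ball of radius $|w|$ about this point lifts. No larger ball does, because the radial geodesic towards $w=0$ has no limit. So $d=|w|$ at such points. But $-\log|w|$ is not convex: it has a strict local maximum on every affine line of the $w$-plane which avoids the origin. Hence $\widetilde Y$ is not Stein.
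\end{proof}

\end{document}
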